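\documentclass[12pt]{article}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{algorithm}
\usepackage[toc,page]{appendix}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}

\title{\bf Stable Counting and Sampling of Perfect Matchings in Planar Bipartite Graphs in $\cO(n^{3/2})$ Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The perfect matchings of a planar graph with $n$ vertices can be counted and sampled with $\cO(n^{3/2})$ arithmetic operations using determinants. However, the matrices involved can be exponentially ill-conditioned, and the published bounds on the number of bit operations are at least quadratic in $n$. We close this gap for approximate counting and sampling on all planar bipartite graphs with arbitrary positive weights. In particular, we show that the partition function is computed exactly by $\cO(n^{3/2})$ additions, multiplications, and divisions, without any subtraction. In floating-point arithmetic with $\cO(\log(n/\varepsilon))$ mantissa bits, the method has relative error at most $\varepsilon$ for every choice of the weights. Furthermore, running it backwards yields a random perfect matching within total variation distance $\varepsilon$ of the dimer distribution. Both tasks thus take $n^{3/2}$ bit operations up to logarithmic factors. This extends the cost and the stability of domino shuffling from subgraphs of an Aztec diamond of order $\cO(\sqrt n)$ to every planar bipartite graph.
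\end{abstract}

\section{Introduction}\label{intro}

The dimer model assigns to each perfect matching of a weighted graph a probability proportional to the product of its edge weights. On a planar graph, the normalizing constant is a Pfaffian, and it is a determinant if the graph is also bipartite \citep{kasteleyn,temperley}. For $n$ vertices, nested dissection \citep{lrt} evaluates it with $\cO(n^{3/2})$ arithmetic operations, and \citet{wilson} draws a random matching at the same cost. With fast matrix multiplication, the count drops to $\tO(n^{\omega/2})$ \citep{yuster}, where $\omega\ge2$ is the matrix multiplication exponent. \citet{curticapean} show that this is optimal in algebraic models when weights of both signs are allowed. These bounds, however, charge one unit for an operation on long numbers. Even for unweighted graphs, Yuster's algorithm needs $\tO(n^{\omega/2+1})$ bit operations. Asking only for an approximation does not immediately help. Kasteleyn matrices as simple as that of the Aztec diamond have exponentially large condition numbers, and \citet{shah}, for instance, use exact integers with more than 1700 digits for this reason. Markov chain methods avoid cancellation but are slower; the approximation scheme of \citet{cgvy} for the permanent takes $\tO(n^3)$ time.

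An alternative is to simplify the graph by local transformations that involve no subtraction; see \citet{fgk} for this model of computation. Generalized domino shuffling \citep{eklp,propp} handles a weighted Aztec diamond of order $k$ in $\cO(k^3)$ such operations. This gives $\cO(n^{3/2})$ for graphs that fit into a diamond of order $\cO(\sqrt n)$. But a planar graph can have $\Omega(n)$ nested cycles, and then the order has to be $\Omega(n)$. \citet{postnikov} shows that every planar bipartite network in a disk can be brought into a normal form by local moves, and \citet{koev} gives accurate cubic algorithms for totally nonnegative matrices in factored form. For electrical networks, \citet{feo} conjectured that $\cO(n^{3/2})$ star--triangle and series--parallel transformations always suffice. This was proved by \citet{aranguri}, following work of \citet{chang} on planar curves. We know of no corresponding result for dimers, and of no published subquadratic bound on the bit complexity of approximate counting or sampling that covers all planar bipartite graphs.

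In this article, we give a subtraction-free algorithm with $\cO(n^{3/2})$ operations for every planar bipartite graph, and we prove that logarithmic precision suffices for both counting and sampling. The algorithm repeatedly replaces the part of the graph inside a disk by a normal form with $\cO(k^2)$ positive parameters, where $k$ edges cross the boundary of the disk. The normal form is that of \citet{postnikov} for the top cell of the nonnegative Grassmannian. We update it with classical identities from total positivity \citep{lusztig,bfz}, in the manner of \citet{koev}. Two further ingredients are needed. First, gluing disks leads to degenerate functions that have no such normal form. We remove the degeneracies with two small parameters, in such a way that the exponents of the floating-point numbers stay short. Second, nested dissection produces regions with holes, to which the normal form does not apply. We construct a dissection that uses disks only and has the same total cost.

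The article proceeds as follows. Section~\ref{sect2} describes the dimer model as a planar network and introduces the normal form. In Section~\ref{sect3}, we present the algorithm and state our results on its cost and accuracy. All proofs are given in the appendices.

\section{Dimer models on planar bipartite graphs}\label{sect2}

Let $G=(V,E)$ be a graph with $n$ vertices and weights $w_e>0$. The partition function and the dimer distribution are
\begin{align*}
Z=\sum_{M}\prod_{e\in M}w_e,\qquad \pi(M)=\frac1Z\prod_{e\in M}w_e,
\end{align*}
where $M$ runs over the perfect matchings of $G$. We make the following assumption.

\begin{assumption}\label{as1}
The graph $G$ is simple, connected, planar, and bipartite, and it has a perfect matching.
\end{assumption}

Components can be treated separately, and a perfect matching is found or excluded in $\cO(n^{3/2})$ time \citep{hk}. We fix a plane drawing and call the two vertex classes black and white. We may also suppose that all degrees are at most three. Indeed, replace a vertex of degree $d>3$ by a path $v_1,u_1,v_2,\dots,u_{d-1},v_d$ with unit weights, where $v_j$ inherits the color of the vertex and its $j$th edge in cyclic order. A perfect matching uses exactly one inherited edge, and this edge determines the matching on the path. The model is thus unchanged, and the new graph has $\cO(n)$ vertices.

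\subsection{Planar networks}\label{secnet}

A \emph{network} is a plane multigraph whose vertices and edges we call \emph{boxes} and \emph{wires}. The wire ends at a box of degree $k$ are numbered clockwise, and the box carries a function $f:\{0,1\}^k\to[0,\infty)$. This function is supported on the strings with a fixed number of ones, which we call \emph{admissible}. An orientation of the wires gives each box the string that has a one for every outgoing end. The weight of the orientation is the product of the corresponding function values.

The graph $G$ is a network in the following way. A black vertex has value $w_e$ if $e$ is its only outgoing edge, a white vertex has value one if it has exactly one incoming edge, and all other values are zero. Orienting matched edges from black to white and all other edges from white to black is a weight-preserving bijection between perfect matchings and orientations of positive weight.

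We also consider networks in a closed disk, where a wire may end on the boundary circle with one or both of its ends. These ends are the \emph{legs}. We always require the union of the network and the circle to be connected. The \emph{function of a disk} with $k$ legs maps $\sigma\in\{0,1\}^k$ to the total weight of the orientations in which leg $j$ points outwards exactly when $\sigma_j=1$. Counting outgoing ends shows that it is again supported on strings with a fixed number of ones. Since $Z>0$, it does not vanish identically for any disk cut out of $G$. To \emph{contract} a disk means to replace its content by one box that is joined to the legs and carries this function. This preserves the total weight of the surrounding network. A \emph{chord} is a simple arc that divides a disk into two disks, avoids the boxes, and crosses wires transversally.

\subsection{Words and rectangle forms}\label{secwords}

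We regard functions on $\{0,1\}^H$ as row vectors and call the $H$ positions \emph{tracks}. The following nonnegative matrices, called \emph{letters}, act on them from the right.
\begin{itemize}
\item $R_i(a)$ keeps every string with weight one. In addition, it changes the bits $10$ on tracks $i,i+1$ to $01$ with weight $a$. We call this change a \emph{hop}.
\item $L_i(a)$ does the same with the hop from $01$ to $10$.
\item $D_i(\alpha,\beta)$ keeps every string, with weight $\alpha$ if bit $i$ is zero and $\beta$ otherwise.
\end{itemize}
A \emph{word} is a product of letters. Each of its entries is a sum over \emph{trajectories}, that is, sequences of strings weighted by the product of the corresponding entries of the letters. We write $v_r$ for the indicator function of the string $1^r0^{H-r}$.

\begin{definition}\label{defrect}
\textbf{Rectangle form.} A rectangle form of type $(H,r)$ is a representation
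\begin{align}\label{rect}
f=c\cdot v_r\prod_{j=1}^{r}\Big(\prod_{l=1}^{H-r}R_{r-j+l}(a_{jl})\Big),\qquad c>0,\quad a_{jl}>0,
\end{align}
where both products are taken from left to right. We call the inner product \emph{row $j$}, and its $l$th factor the letter $(j,l)$.
\end{definition}

A function in rectangle form is positive on all strings with $r$ ones, because row $j$ can carry the $j$th one from the right to any feasible position.

\section{Subtraction-free methods for the dimer model}\label{sect3}

Our algorithm contracts disks until a single box is left, and it stores every new box in rectangle form. We first describe one contraction, and then the order of the contractions.

\subsection{Contraction steps}\label{secstep}

We call a disk \emph{simple} if it is of one of three kinds.
\begin{enumerate}
\item[(a)] It contains no box.
\item[(b)] It contains one box, and its legs in clockwise order are $p_1,\dots,p_j$, then one leg for each end of the box, and then $p_j',\dots,p_1'$, where a wire joins $p_i$ and $p_i'$.
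\item[(c)] It is divided by a chord into two disks that have already been contracted.
\end{enumerate}

\begin{proposition}\label{propword}
Consider a simple disk with $h$ wires and $k$ legs whose boxes are vertices of $G$ or are given in rectangle form. In $\cO(h^2)$ time, one can construct a number $c>0$, integers $p$ and $r$, and a word $X$ with $\cO(h^2)$ letters on $H=\cO(h)$ tracks such that the function of the disk is
\begin{align}\label{compiled}
\sigma\mapsto c\cdot(v_rX)(1^p\sigma0^{H-p-k}).
\end{align}
The number $c$ is the product of the prefactors of the at most two rectangle forms. Apart from the zeros in letters $D_i(1,0)$ and $D_i(0,1)$, every parameter of $X$ is one, an edge weight, or a parameter of a box. The trajectories contributing to \eqref{compiled} are in weight-preserving bijection with the orientations of the disk together with a trajectory for each rectangle form.
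\end{proposition}

Appendix~\ref{appword} contains the proof. The function \eqref{compiled} may vanish on some admissible strings, and then it has no rectangle form. We therefore use two parameters $0<s\ll t\ll1$, which are specified in \eqref{params}. A \emph{contraction step} for a simple disk consists of the following parts.
\begin{enumerate}
\item Append to $X$ the \emph{mixing word}
\begin{align*}
\big(L_{p+k-1}(t)\cdots L_{p+1}(t)\big)^k\big(R_{p+1}(t)\cdots R_{p+k-1}(t)\big)^k.
\end{align*}
\item Replace all zero parameters by $s$. Replace $c\cdot v_r$ by the rectangle form \eqref{rect} in which every $a_{jl}$ equals $s$.
\item Absorb the letters into this rectangle form one at a time (Lemma~\ref{lemupdate}).
\item Restrict the result to the strings $1^p\sigma0^{H-p-k}$ (Lemma~\ref{lemrestrict}), and store it as the new box.
\end{enumerate}
Parts 3 and 4 consist of $\cO(h^3)$ \emph{moves}. A move rewrites at most three letters with $\cO(1)$ additions, multiplications, and divisions.

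The two parameters have different roles. The parameter $t$ changes $Z$ only slightly, and it gives a lower bound on the admissible values that is the same for all stored boxes. The parameter $s$ is so small compared with this bound that its effect is no larger than a rounding error. It can thus be used again in the next step. Without the mixing word, the stored parameters would involve negative powers of $s$, and each step would need a smaller $s$ than the one before.

\subsection{Order of the contractions}\label{secorder}

The \emph{mass} of a disk is $m=\sum_v\deg(v)^2$, where the sum is over its boxes. This is the usual measure of size for planar edge separators \citep{gazit}. The \emph{depth} of a face is the least number of wire crossings on a curve that avoids the boxes and joins the face to the boundary circle. For $i\ge1$, let $U_i$ be the set of boxes all of whose incident faces have depth at least $i$. Each connected component of the subgraph induced by $U_i$ lies in a disk that contains no other box; see Lemma~\ref{lemband}. We call this a \emph{disk of level $i$}.

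Algorithm~\ref{alg} first cuts along a sparse set of levels, as in \citet{lt}. The regions between these levels have holes. We process them from the inside out, so that each hole has become a box by the time it is needed. All further cuts are chords.

\begin{algorithm}[ht]
\caption{Contraction of a disk $\mathcal D$ with $k$ legs and mass $m$}\label{alg}
\begin{enumerate}
\item If $m=0$, apply a contraction step of kind (a) and return.
\item Among the residue classes modulo $\lceil\sqrt m\rceil$, choose one for which the disks with level in this class have the fewest legs in total. Select these disks and $\mathcal D$.
\item For each selected disk, after all selected disks inside it have been contracted:
\begin{enumerate}
\item[(i)] Cut off each box with $\deg(v)^2>m/32$ by a chord, in a disk of kind (b).
\item[(ii)] Give each other box the load $\deg(v)^2/m$, and each leg of $\mathcal D$ the load $1/(k+32\sqrt m)$. As long as a remaining piece has load greater than $1/8$, divide it by the chord of Lemma~\ref{lemchord}.
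\item[(iii)] Contract the disks from (i) directly, and the pieces from (ii) recursively.
\item[(iv)] Remove the chords in reverse order by contraction steps of kind (c).
\end{enumerate}
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{proporder}
Algorithm~\ref{alg} terminates. If its contraction steps involve $h_1,h_2,\dots$ wires, then $\sum_jh_j^3=\cO\big((k+\sqrt m)^3\big)$. The steps do not depend on the weights, and they are found within the same time bound.
\end{proposition}

The proof is in Appendix~\ref{apporder}. We apply the algorithm to a disk that contains all of $G$ except for a short piece of one edge on the outer face. Then $k=2$ and $m=\cO(n)$, so the total cost is $\cO(n^{3/2})$. If $f$ is the function of the last box, the output is $\widehat Z=f(10)+f(01)$.

\subsection{Sampling}\label{secsample}

Each move replaces a short word by another one with the same matrix. A random trajectory of the new word can therefore be converted into one of the old word. We keep the bits that enter and leave the short word, and we redraw the bits in between. To draw a matching, we record all moves, choose a trajectory of the last box, and undo the moves in reverse order. Whenever the beginning of a contraction step is reached, Proposition~\ref{propword} translates the trajectory into trajectories of the boxes that were contracted. This is the principle behind domino shuffling \citep{propp}. The details are in Appendix~\ref{apperror}.

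\subsection{Complexity and error bounds}\label{secthm}

We begin with exact arithmetic. A \emph{subtraction-free circuit} has the weights and the constant one as inputs, and its gates add, multiply, or divide two earlier values.

\begin{theorem}\label{thm1}
\textbf{Subtraction-free complexity:} Under Assumption~\ref{as1}, the polynomial $Z$ is computed by a subtraction-free circuit with $\cO(n^{3/2})$ gates.
\end{theorem}

Subtraction-free identities remain true when $(+,\times,/)$ is replaced by $(\min,+,-)$. Hence, the minimum cost of a perfect matching of $G$ is also computed by a fixed sequence of $\cO(n^{3/2})$ operations of the latter kind, for all real edge costs.

Next, we consider binary floating-point arithmetic, in which every operation has relative error at most the unit roundoff $u$.

\begin{assumption}\label{as2}
The weights are floating-point numbers in $[1/W,W]$, where $W\ge2$ is a power of two, and $0<\varepsilon<1/2$.
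\end{assumption}

\begin{theorem}\label{thm2}
\textbf{Counting in finite precision:} Under Assumptions~\ref{as1} and~\ref{as2}, the deterministic algorithm above returns $\widehat Z$ with $|\widehat Z-Z|\le\varepsilon Z$. It performs $\cO(n^{3/2})$ operations on floating-point numbers with $\cO(\log(n/\varepsilon))$ mantissa bits and $\cO(\log n+\log\log(W/\varepsilon))$ exponent bits.
\end{theorem}

\begin{theorem}\label{thm3}
\textbf{Sampling in finite precision:} Under Assumptions~\ref{as1} and~\ref{as2}, a perfect matching whose law is within total variation distance $\varepsilon$ of $\pi$ can be drawn with the worst-case number of operations and the precision of Theorem~\ref{thm2}.
\end{theorem}

The three theorems are proved in Appendix~\ref{apperror}. For unweighted graphs and inverse polynomial $\varepsilon$, both tasks take $\tO(n^{3/2})$ bit operations. This is below $n^{\omega/2+1}$ for every possible value of $\omega$. The same bound holds if the weights range over $\exp(\pm n^{\cO(1)})$, because $W$ affects only the exponent bits. In particular, the length of the mantissa depends neither on the temperature of the model nor on the condition number of its Kasteleyn matrix.

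\section{Conclusion}

We have shown that the dimer model on any planar bipartite graph can be normalized and sampled with $\cO(n^{3/2})$ operations of logarithmic precision. The classical operation count of nested dissection is thus also a bound on the bit complexity, up to logarithmic factors, once a small error is allowed. Our results are theoretical, and we have not optimized the constants.

Two questions remain. Our normal form relies on the number of ones being conserved, so the method does not cover nonbipartite graphs such as those arising from Ising spin glasses. Moreover, we prove no lower bound, and we do not know whether a stable algorithm can reach the exponent $\omega/2$ of exact arithmetic.

\begin{appendices}

\section{Computing with rectangle forms}\label{apprect}

For an $H\times H$ matrix $g$, let $\Lambda(g)$ be the matrix of all its minors, where a string is identified with the set of its ones. Entries for sets of different sizes are zero. The Cauchy--Binet formula gives $\Lambda(gg')=\Lambda(g)\Lambda(g')$. With matrix units $E_{ij}$, we have $R_i(a)=\Lambda(I+aE_{i,i+1})$. Further, let $B_i(x,a,y)=\Lambda(g)$, where $g$ equals $\left(\begin{smallmatrix}x&0\\a&y\end{smallmatrix}\right)$ in rows and columns $i,i+1$ and the identity elsewhere. Here, $x,y>0$ and $a\ge0$. We treat $B_i$ as a letter on tracks $i,i+1$. Its nonzero entries are among $1,x,y,a,xy$. Multiplying $2\times2$ and $3\times3$ matrices shows that
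\begin{align}
R_i(a)R_i(b)&=R_i(a+b),\label{m1}\\
R_i(a)R_{i+1}(b)R_i(z)&=R_{i+1}\Big(\frac{bz}{a+z}\Big)R_i(a+z)R_{i+1}\Big(\frac{ab}{a+z}\Big),\label{m2}\\
R_i(b)B_i(x,a,y)&=B_i\Big(x+ab,\,a,\,\frac{xy}{x+ab}\Big)R_i\Big(\frac{by}{x+ab}\Big),\label{m3}\\
R_{i-1}(b)B_i(x,a,y)&=B_i(x,a,y)R_{i-1}(bx),\label{m4}\\
R_{i+1}(b)B_i(x,a,y)&=B_i(x,a,y)R_{i+1}(b/y).\label{m5}
\end{align}
Moreover, $v_rR_i(a)=v_r$ for $i\ne r$. Since $g$ is lower triangular, $v_rB_i(x,a,y)$ is $v_r$ times one of $1,x,xy$. A \emph{move} is an application of one of these identities. Letters on disjoint tracks commute, and exchanging them requires no work.

\begin{lemma}\label{lemupdate}
\textbf{Absorbing a letter.} Let $f$ be given in rectangle form of type $(H,r)$, and let $Y$ be a letter $R_i$, $L_i$, or $D_i$ with positive parameters. A rectangle form of $fY$ is obtained with $\cO(H)$ moves.
\end{lemma}

\begin{proof}
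If $r\in\{0,H\}$, only the prefactor changes. Suppose that $0<r<H$.

A letter $L_i$ or $D_i$ is a positive multiple of a letter $B_{i'}$. We move the latter to the left with \eqref{m3}--\eqref{m5} and then absorb it into $c\cdot v_r$. Each index occurs at most once in every row, so this takes $\cO(H)$ moves.

Now let $Y=R_i(z)$. If $i=H-r$, we merge $Y$ with the last letter by \eqref{m1}. Let $i<H-r$. Suppose that a letter with index $i'=i+r-j$ stands directly after row $j$, as is the case for $j=r$. The letters $(j,i)$ and $(j,i+1)$ have indices $i'$ and $i'+1$, and the extra letter commutes with all later letters of the row. We apply \eqref{m2} to these three letters. This restores the row and leaves an extra letter with index $i'+1$, which commutes with all earlier letters of the row. It thus stands directly after row $j-1$. After row $1$ has been passed, the extra letter has index $i+r>r$ and acts trivially on $v_r$.

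Finally, let $i>H-r$. Reversing the order of the tracks and complementing all bits maps $R_i$ to $R_{H-i}$ and $v_r$ to $v_{H-r}$. It maps the letter $(j,l)$ to the letter $(l,j)$ of a form of type $(H,H-r)$. Two letters $(j,l)$ and $(j',l')$ with $j<j'$ and $l>l'$ lie on disjoint tracks, so \eqref{rect} can be read by columns as well as by rows. This reduces the claim to the previous case.
\end{proof}

\begin{lemma}\label{lemrestrict}
\textbf{Restriction.} Let $f$ be given in rectangle form of type $(H,r)$, and let $p\le r\le p+k\le H$. A rectangle form of $\sigma\mapsto f(1^p\sigma0^{H-p-k})$ of type $(k,r-p)$ is obtained with $\cO(H^3)$ moves.
\end{lemma}

\begin{proof}
Along a trajectory of \eqref{rect}, the number of ones on the first $i$ tracks never increases, and it decreases at a hop of $R_i$. For $i\le p$ and for $i\ge p+k$, this number is the same in $1^r0^{H-r}$ and in every admissible string $1^p\sigma0^{H-p-k}$. Hence, no letter with such an index hops, and we delete these letters and the constant tracks. The letters $(j,l)$ with $j\le r-p$ and $l\le p+k-r$ all remain. They can be brought to the front by exchanging letters on disjoint tracks, and they make up a rectangle form of type $(k,r-p)$. We absorb the at most $H^2$ other letters by Lemma~\ref{lemupdate}.
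\end{proof}

\begin{lemma}\label{lemratio}
\textbf{Parameters from values.} In \eqref{rect}, $c=f(1^r0^{H-r})$. Each $a_{jl}$ is a product of two admissible values of $f$ divided by a product of two such values, at strings that depend only on $H,r,j,l$.
\end{lemma}

\begin{proof}
The first claim is clear. For $1\le j\le r+1$ and $1\le l\le H-r+1$, let $\lambda_{jl}$ be the set of letters $(j',l')$ with $j'<j$ or $l'<l$. There is a trajectory that hops exactly at these letters. Let $\tau_{jl}$ be its last string. We show that no other trajectory ends at $\tau_{jl}$.

Ones do not overtake each other. In any trajectory ending at $\tau_{jl}$, the $j'$th one from the right therefore makes an $l'$th hop exactly when $(j',l')\in\lambda_{jl}$. This hop has index $r-j'+l'$, so it occurs at a letter $(j'+e,l'+e)$ for some integer $e=e(j',l')$. It comes after the hops $(j',l'-1)$ and $(j'-1,l')$. By the order of the letters, $e$ is thus nondecreasing in both arguments. As the letters used must exist, $e(1,1)\ge0$, and $e(j',l')\le0$ if $j'=r$ or $l'=H-r$. The set $\lambda_{jl}$ is a union of full rows and full columns, so $e=0$ throughout.

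It follows that $f(\tau_{jl})=c\prod_{(j',l')\in\lambda_{jl}}a_{j'l'}$, and hence
\begin{align*}
a_{jl}=\frac{f(\tau_{j+1,l})\,f(\tau_{j,l+1})}{f(\tau_{jl})\,f(\tau_{j+1,l+1})}.\tag*{\qedhere}
\end{align*}
\end{proof}

\section{Words for simple disks}\label{appword}

\begin{proof}[Proof of Proposition~\ref{propword}]
We first let the length of the strings vary. A \emph{program} starts from the empty string and has three kinds of instructions: apply a letter; insert a prescribed bit at a given position; and delete a given position, keeping only the strings that have a prescribed bit there. We construct a program for the disk with $\cO(h)$ insertions and deletions and $\cO(h^2)$ letters.

For a box in rectangle form, insert its initial string and apply its word. For a black vertex of degree $d$, insert $10^{d-1}$, apply $R_1(1)\cdots R_{d-1}(1)$, and apply $D_i(1,w_e)$ for its $i$th edge $e$, $i=1,\dots,d$. For a white vertex, insert $1^{d-1}0$ and apply $R_{d-1}(1)\cdots R_1(1)$.

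A \emph{cup} inserts $10$ and applies $R(1)$ to these two positions. It creates two complementary bits and so represents a wire between two legs. A \emph{cap} applies $R(1)$ to two adjacent positions and deletes them with the prescribed bits $01$. It sums over the two complementary assignments and so joins two legs by a wire. In both cases, the bits determine whether the letter hops.

Any program can be made to output a cyclic shift of its string. To move the first $j$ bits to the end, create $j$ nested cups, run the program between the two bits of the innermost cup, and join the $j$ left bits of the cups to the first $j$ output bits by nested caps. The right bits of the cups then equal these output bits in their original order.

A disk of kind (a) is a noncrossing pairing of its legs and is produced by cups. For kind (b), create $j$ nested cups and run a cyclic shift of the program of the box inside the innermost one. For kind (c), shift the two programs so that the legs on the chord come last in the first and first in the second. Run them side by side, and join the legs on the chord by nested caps.

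It remains to fix the number of tracks. Let $r$ be the number of inserted ones and $H$ the total number of insertions. We keep the string in the form $1^p\sigma0^q$, where $\sigma$ is the current string of the program. Initially, $\sigma$ is empty and $p=r$. A bit of known value is exchanged with an arbitrary neighboring bit $b$ by the following words, each of which has exactly one trajectory of positive weight on the given input, and this weight is one:
\begin{align*}
1b\to b1&:\ R_i(1)D_{i+1}(0,1), & b1\to1b&:\ L_i(1)D_i(0,1),\\
b0\to0b&:\ R_i(1)D_i(1,0), & 0b\to b0&:\ L_i(1)D_{i+1}(1,0).
\end{align*}
To insert a one or a zero, move it from the left or right block to its position. To delete a bit, enforce its value with $D_i(0,1)$ or $D_i(1,0)$, and move it to the corresponding block. Each of these $\cO(h)$ instructions takes $\cO(H)$ letters. This gives \eqref{compiled} and the stated bijection. As the function of the disk is not zero, we also have $p\le r\le p+k$, which is needed in Lemma~\ref{lemrestrict}.
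\end{proof}

\section{Analysis of the order of the contractions}\label{apporder}

We write $\mathcal D$ for the disk in Algorithm~\ref{alg} and suppose that $m\ge1$. The \emph{band} of a selected disk is its network after all selected disks strictly inside it have been contracted.

\begin{lemma}\label{lemband}
\textbf{Bands.} The disks of all levels can be drawn so that any two are nested or disjoint. The selected disks other than $\mathcal D$ have at most $\sqrt m/2$ legs in total. The bands have total mass at most $5m/4$. In every band, all degrees are at most $\sqrt m$ and all depths are at most $3\sqrt m$.
\end{lemma}

\begin{proof}
Let $S$ be a component of the subgraph induced by $U_i$. A curve from $\partial\mathcal D$ into a region enclosed by $S$ passes through a face incident to $S$. Therefore, all faces in this region have depth at least $i$. A box in the region would thus belong to $U_i$, and by connectivity to $S$. Hence, these regions contain no boxes, and a thin neighborhood of $S$ and of the regions it encloses is a disk whose boxes are those of $S$. This disk meets only faces of depth at least $i$. Taking thinner neighborhoods for higher levels makes the disks nested or disjoint.

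Let $\lo(v)$ and $\hi(v)$ be the least and greatest depth of a face incident to the box $v$. Going around $v$ shows that $\hi(v)-\lo(v)\le\deg(v)/2$. A wire leaving a disk of level $i$ ends at a box $v$ with $\lo(v)<i\le\hi(v)$. The number of legs over all levels is therefore at most
\begin{align*}
\sum_v\deg(v)\big(\hi(v)-\lo(v)\big)\le m/2.
\end{align*}
With $\ell=\lceil\sqrt m\rceil$, the best residue class has at most $m/(2\ell)\le\sqrt m/2$ legs. The contracted disks thus add at most $m/4$ to the total mass, and the bound on the degrees follows.

Consider the band of a disk of level $i$, where $i=0$ for $\mathcal D$, and let $i'\le i+\ell$ be the next selected level. The boxes that arose from disks of level $i'$ have no loops and are not adjacent to each other. So every face of the band that does not touch the boundary is incident to a box $v\notin U_{i'}$. With at most $\sqrt m/2$ crossings around $v$, we reach a face whose depth in $\mathcal D$ is less than $i'$. A shortest curve from there to $\partial\mathcal D$ avoids the disks of level $i'$, and it reaches the boundary of the band within $\ell$ crossings. Finally, $\ell+\sqrt m/2\le3\sqrt m$.
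\end{proof}

The next lemma is a version of the fundamental cycle argument of \citet{lt}.

\begin{lemma}\label{lemchord}
\textbf{Balanced chords.} Consider a disk with depths at most $\delta$ and degrees at most $\Delta$. Let its boxes and legs have nonnegative loads with sum $\mu>0$, none of which exceeds $\mu/4$. In linear time, one can find a chord with at most $2\delta+\Delta+1$ crossings that leaves load at least $\mu/4$ on each side.
\end{lemma}

\begin{proof}
Add the boundary circle to the network, with the legs as vertices. Expand each box of degree greater than three into a tree with degrees at most three, and put its load on one vertex of this tree. In the dual graph, take a breadth-first tree from the exterior face that crosses only wires and boundary arcs. The edges that it does not cross form a spanning tree with degrees at most three.

Root the latter tree at a leaf, and take a lowest vertex whose subtree has load at least $\mu/4$. This vertex has at most two children, so the load of the subtree is less than $3\mu/4$. Let $e$ be the edge to its parent. Follow the dual tree from the exterior face to one side of $e$, cross $e$, and return along the dual tree, drawing common parts of the two paths side by side. The part of this curve inside the disk separates the subtree from the rest, and it crosses wires at most $2\delta+1$ times. If $e$ belongs to an expanded box, we lead the curve around that box so that its load stays on the same side. This adds at most $\Delta$ crossings.
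\end{proof}

\begin{proof}[Proof of Proposition~\ref{proporder}]
For $m=0$, there is one step with $k/2$ wires. Let $m\ge1$. Cutting along a chord does not increase depths, and every part of the network stays connected to the boundary of its piece.

By Lemma~\ref{lemband}, step 3(i) concerns at most $40$ boxes in all bands together. For each of them, the chord follows a shortest curve from the boundary to the box, goes around the box, and returns alongside the same curve. This cuts off a disk of kind (b) with at most $7\sqrt m$ crossings. In step 3(ii), the total load is less than $3$, and each single load is at most $1/32$. Lemma~\ref{lemchord} therefore applies to every piece with load greater than $1/8$, and it produces pieces with load at least $1/32$. Hence, at most $96$ chords are used, each with at most $8\sqrt m$ crossings. Outside the recursive calls, there are thus $\cO(1)$ contraction steps, each with $\cO(k+\sqrt m)$ wires. The depths, the selected disks, and the chords are found in time $\cO((k+m)\log(2m))$.

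Let the recursive calls have masses $m_i$ and $k_i+k_i'$ legs, where $k_i$ counts the legs of $\mathcal D$. For an absolute constant $C$, we have
\begin{align*}
m_i\le\frac m8,\quad\sum_im_i\le\frac{5m}4,\quad k_i\le\frac{k+32\sqrt m}8,\quad\sum_ik_i\le k,\quad\sum_ik_i'\le C\sqrt m.
\end{align*}
The first inequality shows that the recursion terminates. Put $A=10(8+C)$, $\varphi=k+A\sqrt m$, and $\varphi_i=k_i+k_i'+A\sqrt{m_i}$. By Minkowski's inequality,
\begin{align*}
\Big(\sum_i\varphi_i^3\Big)^{1/3}
&\le\frac{k+32\sqrt m}4+C\sqrt m+A\Big(\sqrt{\frac m8}\cdot\frac{5m}4\Big)^{1/3}\\
&\le\frac k4+(8+C+0.8A)\sqrt m\le0.9\,\varphi.
\end{align*}
Each call has cost $\cO(\varphi^3)$ apart from its recursive calls, and the sum of these bounds decreases geometrically with the depth of the recursion. The total is $\cO(\varphi^3)$.
\end{proof}

\section{Error analysis and proofs of the theorems}\label{apperror}

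By Propositions~\ref{propword} and~\ref{proporder}, there is an integer $N=\cO(n^{3/2})$ that exceeds $2|E|$ plus the total number of moves and letters in all contraction steps. We let $u$ be the largest power of two below $\varepsilon/(C_0N)$, where $C_0$ is a sufficiently large absolute constant, and we set
\begin{align}\label{params}
P=(2W)^N,\qquad t=\frac u{P^2},\qquad Q=\frac{2P}{t^N},\qquad s=\frac u{(2Q)^{7N}}.
\end{align}
These numbers are powers of two. Rounding the weights changes the weight of each matching by a factor $1+\cO(Nu)$, so we suppose that they are already rounded.

The \emph{ideal function} of a box is defined recursively. For a vertex of $G$, it is the function in Section~\ref{secnet}. For a box created by a contraction step, it is the function of the simple disk, calculated from the ideal functions of its boxes, and then multiplied by the mixing word. It depends on $t$ but not on $s$.

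\begin{lemma}\label{lemideal}
\textbf{Effect of mixing.} The admissible values of the ideal function of every created box lie in $[2/Q,Q/2]$. After any number of steps, the network with ideal functions has total weight between $Z$ and $(1+u)Z$. The terms in which no mixing letter hops sum to $Z$.
\end{lemma}

\begin{proof}
Expand an ideal value, or the total weight, down to the vertices of $G$. A term is determined by the set of mixing letters that hop and by the strings at the vertices. So there are at most $2^N$ terms, and each is at most $W^N$. The terms without a hop give the value for $G$ itself. The others contain a factor $t$, and their sum is at most $tP=u/P$. This is at most $uZ$, because $Z\ge W^{-N}\ge1/P$. It also follows that every ideal value is at most $P\le Q/2$.

Before the last mixing word is applied, some string has value at least $1/P$, as we see by restricting a perfect matching to the disk. The first half of the mixing word can move all ones to the left, and the second half can move them to any positions. Every admissible string therefore has ideal value at least $t^N/P=2/Q$.
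\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Run the algorithm with the weights, $s$, and $t$ as indeterminates. Every gate of a subtraction-free circuit has the form $s^e(\gamma+\cO(s))$ as $s\to0$, with an integer $e$ and a subtraction-free expression $\gamma$ in the other variables. For a product or a quotient, the coefficients $\gamma$ are multiplied or divided. For a sum, they are added if the exponents agree, and otherwise the one with the smaller exponent is kept. The exponents do not depend on the weights. So the leading coefficients are computed by a subtraction-free circuit with no more gates.

Consider a contraction step whose input boxes store their ideal functions. As $s\to0$, its output tends to the ideal function of the new box, which is positive on all admissible strings by the proof of Lemma~\ref{lemideal}. By Lemma~\ref{lemratio}, the output parameters have finite positive limits. These limits are their leading coefficients, and they give a rectangle form of the ideal function. We eliminate $s$ in this way from one step after another. The resulting circuit has $\cO(N)$ gates and computes a polynomial in $t$ with constant term $Z\ne0$. Taking leading coefficients with respect to $t$ completes the proof.
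\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Define the error of a stored box as the largest absolute difference between the logarithms of its stored and ideal admissible values. We show by induction that a contraction step adds $\cO(u)$ per move, and $\cO(u)$ once, to the sum of the errors of its input boxes. Each box is an input only once. All errors, and all such sums, are then $\cO(Nu)$, which is less than $\log2$ for large $C_0$.

The function of a disk is multilinear in its boxes with nonnegative coefficients, and the mixing word is nonnegative. With $s=0$ and exact arithmetic, the error of the new box would thus be at most the sum of the input errors. By Lemma~\ref{lemideal}, its admissible values would be at least $1/Q$. Further, the admissible values of the stored input boxes lie in $[1/Q,Q]$, so their parameters lie in $[Q^{-4},Q^4]$ by Lemma~\ref{lemratio}. There are at most $2^N$ trajectories, and each one that contains a factor $s$ has weight at most $sQ^{4N+2}$. The relative change caused by $s$ is therefore at most
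\begin{align}\label{serror}
2^NsQ^{4N+3}\le s(2Q)^{7N}=u.
\end{align}

Next, consider a move. Its new parameters are obtained from the stored ones by $\cO(1)$ operations without subtraction, so they have relative error $\cO(u)$. The entries of the new letters are monomials of degree at most two in these parameters. All other letters are nonnegative. Hence, every value of the represented function changes by a factor $1+\cO(u)$. This completes the induction. With Lemma~\ref{lemideal}, we obtain $|\log(\widehat Z/Z)|=\cO(Nu)$, and the error bound follows for large $C_0$.

It remains to bound the exponents. Call $|\log a|$ the size of a positive number $a$. The size of $s$ is $\cO(N^3\log(W/\varepsilon))$, and all parameters at the beginning of part 3 of a step lie in $[s,1/s]$. Up to a factor of two, each admissible value of an intermediate rectangle form in part 3 is a nonempty sum of at most $2^N$ products of at most $N+2$ of these parameters. By Lemma~\ref{lemratio}, the parameters of this form have size $\cO(N\log(1/s))$. The same argument for part 4 gives $\cO(N^2\log(1/s))$. While a single letter is being absorbed, each application of \eqref{m2} increases the size of its parameter by at most the sizes of $a$ and $b$ plus one. In \eqref{m3}, $a$ and $xy$ stay fixed, and $x$ increases by $ab$. All numbers in a step thus have size $N^{\cO(1)}\log(W/\varepsilon)$. At the end of the step, the parameters are again in $[Q^{-4},Q^4]$, so the sizes do not accumulate from one step to the next. This gives the stated number of exponent bits.
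\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
At any time of the computation, a \emph{configuration} consists of an orientation of the current network and, for every box given by a word, a trajectory that ends at the string of the box. For the box under construction, this string is padded as in \eqref{compiled} until the constant tracks are deleted. The weights define a probability distribution on the configurations. The first of these distributions is $\pi$. The last one has two outcomes. We go through the $\cO(N)$ changes in reverse order and convert a sample after each change into a sample before it. There are three kinds of change.

First, consider parts 1 and 2 of a contraction step. By Proposition~\ref{propword}, the new configurations with no factor $s$ and no hop in the new mixing word are in weight-preserving bijection with the old configurations. By \eqref{serror}, Lemma~\ref{lemideal}, and the bound on the errors of the boxes, all other configurations have total probability $\cO(u)$. If one of them occurs, we stop and return a fixed perfect matching.

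Second, consider a move. Without rounding, it replaces a word with at most three letters by one with the same matrix, or with the same action on $v_r$. Keeping the entering and leaving bits and redrawing the bits in between from the old weights then gives the old distribution exactly. Rounding changes the weight of each configuration by a factor $1+\cO(u)$ and preserves the support. The redrawing has $\cO(1)$ outcomes and can be done within total variation distance $\cO(u)$, never choosing an outcome of weight zero, with $\cO(\log(1/u))$ random bits.

Third, Lemma~\ref{lemrestrict} deletes letters that never hop and tracks that are constant. This is a weight-preserving bijection.

Total variation distance does not increase when the same random map is applied to two laws. The errors therefore add up to $\cO(Nu)\le\varepsilon$. We store a trajectory as one bit for each segment of a track between consecutive letters on that track. A move is then undone in $\cO(1)$ operations, and the other changes are undone in time linear in the number of letters. The total is $\cO(N)=\cO(n^{3/2})$.
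\end{proof}

\end{appendices}

\begin{thebibliography}{99}\small

\bibitem[Aranguri et~al.(2022)]{aranguri}
S.~Aranguri, H.-C. Chang, and D.~Fridman. Untangling planar graphs and curves by staying positive. In \emph{Proc. ACM--SIAM Symposium on Discrete Algorithms}, 2022.

\bibitem[Berenstein et~al.(1996)]{bfz}
A.~Berenstein, S.~Fomin, and A.~Zelevinsky. Parametrizations of canonical bases and totally positive matrices. \emph{Advances in Mathematics}, 122:49--149, 1996.

\bibitem[Chang and Erickson(2017)]{chang}
H.-C. Chang and J.~Erickson. Untangling planar curves. \emph{Discrete \& Computational Geometry}, 58:889--920, 2017.

\bibitem[Chen et~al.(2026)]{cgvy}
X.~Chen, H.~Guo, E.~Vigoda, and X.~Yang. An $\widetilde O(n^3)$-time FPRAS for the permanent. arXiv:2609.20717, 2026.

\bibitem[Curticapean and Wang(2026)]{curticapean}
R.~Curticapean and J.~Wang. Planar perfect matching counting is as hard as determinants. arXiv:2606.03975, 2026.

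\bibitem[Elkies et~al.(1992)]{eklp}
N.~Elkies, G.~Kuperberg, M.~Larsen, and J.~Propp. Alternating-sign matrices and domino tilings, I and II. \emph{Journal of Algebraic Combinatorics}, 1:111--132 and 219--234, 1992.

\bibitem[Feo and Provan(1993)]{feo}
T.~A. Feo and J.~S. Provan. Delta-wye transformations and the efficient reduction of two-terminal planar graphs. \emph{Operations Research}, 41:572--582, 1993.

\bibitem[Fomin et~al.(2016)]{fgk}
S.~Fomin, D.~Grigoriev, and G.~Koshevoy. Subtraction-free complexity, cluster transformations, and spanning trees. \emph{Foundations of Computational Mathematics}, 16:1--31, 2016.

\bibitem[Gazit and Miller(1990)]{gazit}
H.~Gazit and G.~L. Miller. Planar separators and the Euclidean norm. In \emph{Proc. SIGAL International Symposium on Algorithms}, 1990.

\bibitem[Hopcroft and Karp(1973)]{hk}
J.~E. Hopcroft and R.~M. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. \emph{SIAM Journal on Computing}, 2:225--231, 1973.

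\bibitem[Kasteleyn(1963)]{kasteleyn}
P.~W. Kasteleyn. Dimer statistics and phase transitions. \emph{Journal of Mathematical Physics}, 4:287--293, 1963.

\bibitem[Koev(2007)]{koev}
P.~Koev. Accurate computations with totally nonnegative matrices. \emph{SIAM Journal on Matrix Analysis and Applications}, 29:731--751, 2007.

\bibitem[Lipton et~al.(1979)]{lrt}
R.~J. Lipton, D.~J. Rose, and R.~E. Tarjan. Generalized nested dissection. \emph{SIAM Journal on Numerical Analysis}, 16:346--358, 1979.

\bibitem[Lipton and Tarjan(1979)]{lt}
R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. \emph{SIAM Journal on Applied Mathematics}, 36:177--189, 1979.

\bibitem[Lusztig(1994)]{lusztig}
G.~Lusztig. Total positivity in reductive groups. In \emph{Lie Theory and Geometry}, pages 531--568. Birkh\"auser, 1994.

\bibitem[Postnikov(2006)]{postnikov}
A.~Postnikov. Total positivity, Grassmannians, and networks. arXiv:math/0609764, 2006.

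\bibitem[Propp(2003)]{propp}
J.~Propp. Generalized domino-shuffling. \emph{Theoretical Computer Science}, 303:267--301, 2003.

\bibitem[Shah et~al.(2025)]{shah}
J.~Shah, L.~Shou, J.~Shuler, and V.~Galitski. Breakdown of the thermodynamic limit in quantum spin and dimer models. arXiv:2506.15769, 2025.

\bibitem[Temperley and Fisher(1961)]{temperley}
H.~N.~V. Temperley and M.~E. Fisher. Dimer problem in statistical mechanics---an exact result. \emph{Philosophical Magazine}, 6:1061--1063, 1961.

\bibitem[Wilson(1997)]{wilson}
D.~B. Wilson. Determinant algorithms for random planar structures. In \emph{Proc. ACM--SIAM Symposium on Discrete Algorithms}, 1997.

\bibitem[Yuster(2008)]{yuster}
R.~Yuster. Matrix sparsification for rank and determinant computations via nested dissection. In \emph{Proc. IEEE Symposium on Foundations of Computer Science}, 2008.

\end{thebibliography}

\end{document}
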